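# Tarry's problem and Fourier restriction for Parsell–Vinogradov manifolds in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the singular integral of Tarry's problem in $n$ variables and degree $k$ converges exactly when $p>\binom{n+k}{n+1}+n$. This answers a question raised by Arkhipov, Chubarikov and Karatsuba in 1979. More generally, we determine the full $L^q\to L^p$ range of the Fourier extension operator for every Parsell–Vinogradov manifold.

## 1. Introduction

Let $n,k\ge2$ and put
$$N=\binom{n+k}{n}-1,\qquad K=\binom{n+k}{n+1}.$$
Let $V$ be the space of real polynomials of degree at most $k$ on $\mathbb R^n$, and let $\bar V=V/\mathbb R\cong\mathbb R^N$. Spaces of polynomials carry Lebesgue measure in the monomial coefficients. With $e(t)=e^{2\pi it}$, set
$$Ef(P)=\int_{\mathbb R^n}f(x)\,e(P(x))\,dx .$$
We regard $|Ef|$ as a function on $\bar V$. Thus $E$ is the extension operator of the Parsell–Vinogradov manifold, parametrized by $\Phi(x)=(x^\alpha)_{1\le|\alpha|\le k}$. The singular integral of Tarry's problem is $\|E1_{[0,1]^n}\|_p^p$. Its convergence exponent $p_{n,k}$ is the infimum of the $p$ for which it is finite.

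**Theorem A.** $E1_{[0,1]^n}\in L^p(\bar V)$ if and only if $p>K+n$. In particular $p_{n,k}=K+n$.

**Theorem B.** If $p>K+n$ and $K/p+1/q=1$, then
$$\|Ef\|_{L^p(\bar V)}\le C_{n,k,p}\|f\|_{L^q(\mathbb R^n)}.$$
For $1\le p,q\le\infty$, the operator $E:L^q([0,1]^n)\to L^p(\bar V)$ is bounded if and only if $p>K+n$ and $K/p+1/q\le1$.

### Previous results

For $n=1$, the problem was posed by Hua and solved by Arkhipov, Chubarikov and Karatsuba [1]. The corresponding extension theorem is due to Drury [10]. For $n\ge2$ the following was known.

* Arkhipov, Chubarikov and Karatsuba [1] proved $p_{n,k}\le nK+n$ and asked for the exact value.
* Ikromov [14] proved $p_{n,k}\ge K+1$. Bi and Sun [4] recently improved this to $p_{n,k}\ge K+n$, and expected this exponent to be sharp.
* For $k=2$, Mockenhaupt [16] proved $p_{n,2}=2n+2$. See also [2, 17] for extension estimates in this case.
* For $n=2$, Basu, Guo, Zhang and Zorin-Kranich [3] proved $p_{2,k}=K+2$. They deduced the sharp $L^\infty\to L^p$ estimate when $k\not\equiv1\pmod 4$.

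The new results are the convergence in Theorem A for all $n,k\ge3$, and Theorem B for all $n\ge2$, $k\ge3$. For example, the bounds above give $18\le p_{3,3}\le48$, and we obtain $p_{3,3}=18$. Theorem A also shows that the uniqueness theorem of [4] is sharp up to the endpoint.

### Method

We start from the argument by which Brandolini, Gigante, Greenleaf, Iosevich, Seeger and Travaglini [6, §4], adapting an idea of [1], obtain sharp average decay for curves. They discretize the position of the stationary point, count the positions, and measure the convex set of phases belonging to each position.

In several variables the stationary point becomes a curved set, which we describe by a polynomial map $\psi$. We count the possible maps $\psi$ one variable at a time (Lemma 6). We measure the convex set of phases by projecting the image of $\psi$ from its own points (Lemma 5). If this image is not close to a hyperplane, the gain in the second step exactly pays for the first, and the resulting exponent is $K$. The remaining $n$ comes from the choice of a hyperplane.

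The use of o-minimality for oscillatory integrals comes from [3]. Measures of level sets of the phase, used there, cannot give an exponent below $N$, and $K+n<N$ when $n$ is large compared with $k$. We therefore keep track of cancellation at every scale (Lemma 3).

We also borrow the following devices:

* two-ends and broad–narrow reductions [5, 19];
* Taylor approximation of Yomdin–Gromov charts, as in [15];
* determinants of jets, as in [12];
* positivity at even exponents, as in [3, 16].

## 2. Conventions and quoted results

An exponent denoted by $C$ depends only on $n$ and $k$. Implied constants may also depend on $p$ and on an auxiliary parameter $\epsilon$. They never depend on phases, on scales, or on the parameter $\mu$ below. The closed unit ball of $\mathbb R^n$ is $\mathbb B$. A *unit affine function* is an affine $\ell$ with $|\nabla\ell|=1$.

**Polynomials.** On polynomials of degree at most $l$ in $j$ variables, composition with an affine map $g$ has determinant
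$$(\det g)^{\binom{j+l}{j+1}}. \tag{2.1}$$
In particular, $P\mapsto P\circ g$ multiplies volume in $\bar V$ by $|\det g|^K$. We use the following standard fact.

**(P)** For polynomials $Q$ of bounded degree on a fixed cube or ball, all norms are equivalent. Moreover $|\{|Q|<t\sup|Q|\}|\to0$ as $t\to0$, uniformly in $Q$.

**Convex bodies.** For a symmetric convex body $\mathcal K$ and a subspace $H$, write $\mathcal K/H$ for the image of $\mathcal K$ in the quotient. Then
$$|\mathcal K|\sim|\mathcal K\cap H|\,|\mathcal K/H|. \tag{2.2}$$

**Test functions.** For an ellipsoid $B=g\mathbb B$, let $\mathcal T_r(B)$ be the set of $\varphi\in C^r(\mathbb R^n)$ supported in $B$ with $\|\varphi\circ g\|_{C^r}\le1$. We use a rotation-invariant $C^r$ norm. Suppose $\varphi\in\mathcal T_r(B)$ is supported in an ellipsoid $B'$ that lies in a translate of $\lambda B$, with $\lambda\ge1$. Then
$$\varphi\in\lambda^r\,\mathcal T_r(B'). \tag{2.3}$$

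**O-minimality.** "Definable" refers to the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$. The constants in the following facts are uniform in definable families.

* **(O1)** The integral of a semialgebraic family of bounded, compactly supported functions is a definable function of the parameters [8].
* **(O2)** Given $l\ge0$ and a definable $H:\mathbb R\to\mathbb R$, there are $O(1)$ points such that, on each complementary interval, $H$ is $C^{l+1}$ and $H^{(l)}$ is monotone and of constant sign [9].
* **(O3)** Definable choice holds, definable maps do not raise dimension, and the boundary of a definable subset of $\mathbb R^n$ has dimension less than $n$ [9].
* **(O4)** Given $r$, a definable set of dimension at most $d$ in a fixed ball is the union of the images of $O(1)$ maps on $(0,1)^d$ with $C^r$ norm $O(1)$. This is the Yomdin–Gromov theorem in the form of Pila and Wilkie [18]. In particular, such a set is covered by $O(\delta^{-d})$ balls of radius $\delta\le1$.

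**A determinant inequality.** If $F\subset\mathbb R^n$, $|F|=1$ and $0<\gamma<1$, then by [7] or [11, Theorem 1],
$$\int_{F^{n+1}}|\det(y_1-y_0,\dots,y_n-y_0)|^{-\gamma}\,dy\le C_{n,\gamma}. \tag{2.4}$$

## 3. Broad phases and their charts

Fix $\epsilon$ such that $1/\epsilon\ge10$ is an integer, and let $r=10n^2\epsilon^{-2}$. Put
$$\vartheta(s)=(1-64s^2)_+^{2r+1},\qquad\theta=\vartheta^{(r)}.$$
Then $\theta$ is semialgebraic, $C^r$, and supported in $[-\frac18,\frac18]$. Also $\int\theta(s)e(-s)\,ds\neq0$.

Fix a constant $A$. For $\mu>0$, call $P\in V$ **$\mu$-broad** if there is $\varphi\in\mathcal T_r(\mathbb B)$ such that
$$\Big|\int\varphi\,\theta(P)\Big|\ge\mu,\qquad\Big|\int\varphi'\,\theta(P)\Big|\le A|B|^\epsilon\mu \tag{3.1}$$
for every ellipsoid $B$ and every $\varphi'\in\mathcal T_r(B)$ with $\operatorname{supp}\varphi'\subset\operatorname{supp}\varphi$.

Let $\Omega_t(\mu)\subset\bar V$ be the open set of classes of polynomials $P+R$, where $P$ is $\mu$-broad, $R\in V$ and $\sup_{\mathbb B}|R|<t$.

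**Proposition 1.** $|\Omega_1(\mu)|\lesssim_A\mu^{-K-C\epsilon}$.

The proof occupies §§3–4. If $P$ is $\mu$-broad, then $|\{x\in\mathbb B:|P(x)|\le1\}|\gtrsim\mu$. Hence $\mu\lesssim1$, and by (P) the set $\Omega_1(\mu)$ is uniformly bounded when $\mu\gtrsim1$. We may therefore assume that $\mu$ is sufficiently small. Set
$$\kappa=\mu^\epsilon,\qquad\Delta=\{\kappa^3,\kappa^4,\dots,\kappa^{3/\epsilon}\}.$$

### 3.1. Few levels fail to cancel

**Lemma 2.** Let $0\le m\le n$ and $0<\eta<1$, and let $P$ be any polynomial of degree at most $k$ on $\mathbb R^m$. Consider the $t\in\mathbb R$ such that
$$\Big|\int_{[-1,1]^m}a(z)\,\theta\big(P(z)+R(z)+t\big)\,dz\Big|\ge\eta$$
for some $a$ and some real $R$, both of $C^r$ norm $O(1)$. These $t$ are covered by $O(\eta^{-(m+1)/r})$ unit intervals.

*Proof.* For $m=0$ the integral is an evaluation and the claim is clear. Otherwise, divide the cube into cubes $\tau$ with centers $z_\tau$ and side $h\sim c\eta^{1/r}$, where $c$ is small.

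On $\tau$, expand $\theta$ about $P(z)+R(z_\tau)+t$, and then expand each $a\,(R-R(z_\tau))^l$ about $z_\tau$. Up to an error $O(h^r)$, the integrand is a linear combination with bounded coefficients of the functions
$$z^\alpha\,\theta^{(l)}(P(z)+t'),\qquad|\alpha|,l<r,\quad t'=t+R(z_\tau).$$

The function
$$H(s)=|\tau|^{-1}\int_{\tau\cap\{P\le s\}}z^\alpha\,dz$$
is bounded by $1$ and belongs to a fixed definable family. Let $Z_\tau$ be a nonempty set of $O(1)$ points that works in (O2) for the $r$-th derivative and for all $\alpha$. Then
$$|H^{(r)}(s)|\lesssim\operatorname{dist}(s,Z_\tau)^{-r}.$$
Indeed, on an interval of length $\operatorname{dist}(s,Z_\tau)$ on one side of $s$, the function $H^{(r)}$ has constant sign and modulus at least $|H^{(r)}(s)|$, while all $r$-th differences of $H$ are $O(1)$.

If $\operatorname{dist}(-t',Z_\tau)\ge1$, integration by parts gives
$$|\tau|^{-1}\Big|\int_\tau z^\alpha\theta^{(l)}(P+t')\Big|=\Big|\int\vartheta^{(l+1)}(s+t')H^{(r)}(s)\,ds\Big|\lesssim\operatorname{dist}(-t',Z_\tau)^{-r}.$$
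So $-t$ lies within $O(\eta^{-1/r})$ of $\bigcup_\tau Z_\tau$. This set has $O(\eta^{-m/r})$ points and does not depend on $a$ or $R$. ∎

### 3.2. A multiscale stationary set

Fix a real, radial, semialgebraic $C^r$ function $\zeta$ supported in $\mathbb B$, with integral $1$ and vanishing moments of orders $1,\dots,r-1$. A suitable radial polynomial times $(1-|x|^2)_+^{r+1}$ will do. Put $\zeta_\delta=\delta^{-n}\zeta(\cdot/\delta)$ and define
$$G_\delta(P)=\{x:|\theta(P)*\zeta_\delta(x)|\ge\mu^2\},$$
$$S(P)=\{x\in2\mathbb B:\operatorname{dist}(x,G_\delta(P))\le2\delta\ \text{ for all }\delta\in\Delta\}.$$
By (O1), these sets form definable families in $(P,\mu)$.

**Lemma 3.** Suppose $\varphi_0\in C^r$ is supported in $\mathbb B$, $|\varphi_0|\lesssim1$ and $|D^r\varphi_0|\lesssim\kappa^{-2r}$. Then
$$\Big|\int\varphi_0\,\theta(P)\Big|\lesssim\big|\{x\in S(P):\operatorname{dist}(x,\operatorname{supp}\varphi_0)\le2\kappa^3\}\big|+\mu^2.$$

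*Proof.* Let $\delta_l=\kappa^{l+2}$. For $1\le l\le J=3/\epsilon-2$, define
$$\varphi_l=(\varphi_{l-1}1_{G_{\delta_l}(P)})*\zeta_{\delta_l}.$$
Then $|\varphi_l|\lesssim1$ and $|D^r\varphi_l|\lesssim\delta_l^{-r}$. The moment conditions give $\varphi_{l-1}*\zeta_{\delta_l}=\varphi_{l-1}+O(\kappa^r)$. Since $\kappa^r\le\mu^2$,
$$\int\varphi_{l-1}\theta(P)=\int\varphi_{l-1}\,(\theta(P)*\zeta_{\delta_l})+O(\mu^2)=\int\varphi_l\,\theta(P)+O(\mu^2).$$
Finally, $\sum_{i\ge l}\delta_i\le2\delta_l$, so $\varphi_J$ is supported in the set in the statement. ∎

### 3.3. Charts

A **chart** for $P$ is a polynomial map $\psi:[0,1]^n\to3\mathbb B$ of degree less than $r$ with three properties:

* **(C1)** $\operatorname{dist}(\psi(u),G_\delta(P))\le3\delta$ for all $u$ and all $\delta\in\Delta$.
* **(C2)** $\sup|\det d\psi|\ge\kappa\mu$.
* **(C3)** $\sup|\ell\circ\psi|\ge\kappa$ for every unit affine function $\ell$.

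**Lemma 4.** Every $\mu$-broad $P$ has a chart.

*Proof.* Parametrize $S(P)$ by (O4). Divide the parameter cubes into cubes of side $\sim\mu^{4/r}$, and rescale each to $[0,1]^n$. This splits $S(P)$ into at most $L$ pieces, where $L\sim\mu^{-4n/r}$. The parametrization of each piece is within $O(\mu^4)$, in $C^1$, of its Taylor polynomial $\psi$ of degree $r-1$. Since $\min\Delta=\mu^3$, every such $\psi$ satisfies (C1).

Suppose none of them is a chart. The pieces for which (C2) fails have total measure $O(L\kappa\mu)$. The remaining pieces lie in at most $L$ slabs $\{|\ell_i|\le2\kappa\}$, where the $\ell_i$ are unit affine functions. Consider the metric
$$\mathfrak g_x(v)=|v|^2+\sum_i\frac{(\nabla\ell_i\cdot v)^2}{\kappa^2+\ell_i(x)^2}.$$
If $\mathfrak g_x(y-x)\le\frac14$, then $\frac14\mathfrak g_x\le\mathfrak g_y\le4\mathfrak g_x$. Thus $\mathfrak g$ is slowly varying, with absolute constants.

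By [13, Theorem 1.4.10], there is a partition of unity $\{\chi_\nu\}$ with $\chi_\nu\in O(1)\mathcal T_r(B_\nu)$, where the ellipsoids $B_\nu=\{x:\mathfrak g_{x_\nu}(x-x_\nu)\le\frac14\}$ have bounded overlap. The number of them that meet $\mathbb B$ is
$$\lesssim\int_{2\mathbb B}\sqrt{\det\mathfrak g_x}\,dx\lesssim(L\log(1/\kappa))^n .$$
For the last inequality, the Cauchy–Binet formula bounds the integrand by the sum of the absolute Jacobians of all $n$-tuples chosen from the functions $x_j$ and $\operatorname{arsinh}(\ell_i/\kappa)$. By a change of variables, each such Jacobian has integral $O(\log^n(1/\kappa))$.

Let $\varphi$ be as in (3.1). Call $\nu$ *near* if $|\ell_i(x_\nu)|\le10\kappa$ for some $i$. In that case $|B_\nu|\lesssim\kappa$, so (3.1) gives
$$\Big|\int\varphi\chi_\nu\,\theta(P)\Big|\lesssim\kappa^\epsilon\mu.$$

Let $\varphi_0$ be the sum of the other $\varphi\chi_\nu$. On its support, $|\ell_i|\ge4\kappa$ for all $i$. Also $|D^r\varphi_0|\lesssim\kappa^{-2r}$, because $\mathfrak g_x(v)\le\kappa^{-4}|v|^2$. Lemma 3 therefore gives $|\int\varphi_0\theta(P)|\lesssim L\kappa\mu+\mu^2$.

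Altogether,
$$\mu\lesssim(L\log(1/\kappa))^n\kappa^\epsilon\mu+L\kappa\mu+\mu^2.$$
Here $L^n\sim\mu^{-2\epsilon^2/5}$ and $\kappa^\epsilon=\mu^{\epsilon^2}$. This is impossible for small $\mu$. ∎

## 4. Proof of Proposition 1

For $0\le j\le n$, let $V_j\subset V$ consist of the polynomials in $x_1,\dots,x_j$. For $j\ge1$ put
$$d_j=\dim(V_j/V_{j-1})=\binom{j+k-1}{j},\qquad c_j=\binom{j+k-1}{j+1}.$$
Pascal's rule gives
$$d_j+c_j=d_{j+1}\quad(j<n),\qquad d_n+c_n=K. \tag{4.1}$$

For a chart $\psi$, define
$$a_j=\sup_{[0,1]^n}\|\wedge^jd\psi\|,\qquad\mathcal K_j=\Big\{Q\in V_j:\sup_{[0,1]^n}|Q\circ\psi|\le1\Big\},\qquad v_j=|\mathcal K_j|.$$
Here $\|\wedge^jd\psi\|$ is the Euclidean norm of the vector of $j\times j$ minors. We have
$$\kappa\mu\le a_n\lesssim a_{n-1}\lesssim\dots\lesssim a_0=1,\qquad1\lesssim v_j\lesssim\mu^{-C}. \tag{4.2}$$
The last bound holds because, by (C2) and the inverse function theorem, the image of $\psi$ contains a ball of radius $\gtrsim(\kappa\mu)^2$.

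### 4.1. The phases belonging to one chart

**Lemma 5.** For every chart, $v_n\lesssim\kappa^{-C}\prod_{j=1}^na_j^{-c_j}$.

*Proof.* Let $\Psi=(1,\psi)$, with values in $\mathbb R^{n+1}$. For $0\le j\le n$, choose a set $J_j$ of $j$ indices such that $\sup|\bigwedge_{i\in J_j}\partial_i\psi|\gtrsim a_j$. For points $u_0,\dots,u_n\in[0,1]^n$, consider
$$D_j=\det\big(\Psi(u_j),\,(\partial_i\Psi(u_j))_{i\in J_j},\,\Psi(u_{j+1}),\dots,\Psi(u_n)\big).$$
We have $\sup|D_j|\gtrsim\kappa^na_j$. To see this, first choose $u_j$ to maximize the wedge product. Then use (C3) to choose each of $\psi(u_{j+1}),\dots,\psi(u_n)$ at distance at least $\kappa$ from the affine subspace spanned so far.

The $D_j$ are polynomials of bounded degree. By (P), there is a single tuple $(u_0,\dots,u_n)$ at which
$$|D_j|\gtrsim\kappa^na_j\qquad\text{for all }j.$$
In particular $\kappa^n\lesssim|D_0|\lesssim1$.

Identify $V$ with the forms of degree $k$ on $\mathbb R^{n+1}$. Use the linear coordinates $X_0,\dots,X_n$ in which $\Psi(u_0),\dots,\Psi(u_n)$ is the standard basis. This changes volume in $V$ by a factor $O(\kappa^{-C})$. Write $\Psi=(\Psi_0,\dots,\Psi_n)$ in these coordinates, and let $W_j$ be the space of forms in $X_0,\dots,X_j$.

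Fix $j\ge1$. For $Q\in W_j$ and $y\in\mathbb R^j$, put $\tilde Q(y)=Q(y,1)$. The class of $Q$ in $W_j/W_{j-1}$ is exactly the $(k-1)$-jet of $\tilde Q$ at $0$. Near $u_j$,
$$Q\circ\Psi=\Psi_j^k\cdot(\tilde Q\circ\Gamma),\qquad\Gamma=(\Psi_0,\dots,\Psi_{j-1})/\Psi_j .$$
Restrict this identity to the $j$-plane through $u_j$ in the directions $J_j$. On that plane,
$$\Psi_j(u_j)=1,\qquad\Gamma(u_j)=0,\qquad|\det d\Gamma(u_j)|=|D_j/D_0|\gtrsim\kappa^na_j.$$

Consider the linear map taking the $(k-1)$-jet of $\tilde Q$ at $0$ to the $(k-1)$-jet of $Q\circ\Psi$ at $u_j$ along the plane. It is block triangular by degree, with the same diagonal blocks as composition with $d\Gamma(u_j)$. By (2.1), its determinant is $(\det d\Gamma(u_j))^{c_j}$.

If $Q\in\mathcal K_n$, then the jet of $Q\circ\Psi$ is $O(1)$ by (P). Hence
$$|(\mathcal K_n\cap W_j)/W_{j-1}|\lesssim(\kappa^na_j)^{-c_j}.$$
Evaluation at $u_0$ gives $|\mathcal K_n\cap W_0|\le2$. Multiplying these bounds and using (2.2) proves the lemma. ∎

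### 4.2. Counting charts

Consider the pairs $(P,\psi)$ such that $\psi$ is a chart for $P+R$, for some $R\in V$ with $\sup_{\mathbb B}|R|\le1$. They form a definable family of sets as $\mu$ varies. By Lemma 4, their first components cover $\Omega_1(\mu)$. We make two reductions.

Let $\pi_j$ be the projection onto the first $j$ coordinates. For unit decomposable $j$-vectors $\omega_j$, $1\le j\le n$, the function
$$O\mapsto\prod_j\langle O\omega_j,e_1\wedge\dots\wedge e_j\rangle$$
is analytic and not identically zero on $SO(n)$. By compactness, one of a fixed finite set of rotations makes its modulus $\gtrsim1$. The set of pairs is rotation invariant. So, after splitting it into $O(1)$ classes and rotating each class, we may assume
$$\sup\|\wedge^jd(\pi_j\psi)\|\gtrsim a_j\qquad(1\le j\le n). \tag{4.3}$$

Next, by (4.2), we split into $O(\log^C(1/\mu))$ classes on which every $a_j$ and every $v_j$ is constant up to a factor $2$. Let $\mathcal G$ be one resulting class. All these classes belong to a fixed definable family.

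**Lemma 6.** Let $1\le j\le n$ and $P_0\in V$. Let $X$ be the image in $(P_0+V_j)/V_{j-1}$ of
$$\{P\in P_0+V_j:(P,\psi)\in\mathcal G\text{ for some }\psi\}.$$
Then
$$|X|\lesssim\kappa^{-C}\Big(\frac{a_{j-1}}{a_j}\Big)^{d_j}\frac{v_j}{v_{j-1}}.$$

*Proof.* **Step 1: discretizing the chart.** Put $w=a_j/a_{j-1}$, so that $\kappa\mu\lesssim w\lesssim1$. Let $\delta$ be the largest element of $\Delta$ with $\delta\le\kappa w$. Then $\delta\gtrsim\kappa^3w$.

For $\xi\in X$, definably choose a pair $(P_\xi,\psi_\xi)\in\mathcal G$ with $P_\xi$ representing $\xi$, and a corresponding perturbation $R_\xi$. The coefficient vectors of the $\psi_\xi$ form a bounded definable set of dimension at most $d_j$. By (O4), $X$ splits into $O(\delta^{-d_j})$ measurable parts, on each of which the $\psi_\xi$ are uniformly within $\delta$ of one another.

Fix one part $X'$, and let $(P,\psi)$ be the pair chosen for one of its elements. It suffices to prove
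$$|X'|\lesssim\kappa^{-C}v_j/v_{j-1}. \tag{4.4}$$
By exhaustion, we may assume $|X'|<\infty$. For $\xi\in X'$ put $Q_\xi=P_\xi-P\in V_j$. Write $x=(y,z)\in\mathbb R^j\times\mathbb R^{n-j}$, and correspondingly $\psi=(\psi',\psi'')$.

**Step 2: most slices fail to cancel.** By (4.3) and (P), there is a cube $I$ of side $\sim1$, with $2I\subset[0,1]^n$, such that a fixed $j\times j$ minor of $d\psi'$ has modulus $\gtrsim a_j$ on $2I$.

Let $\xi\in X'$ and $u\in I$. By (C1) for $\psi_\xi$, there is $x^*\in G_\delta(P_\xi+R_\xi)$ with $|x^*-\psi(u)|\le5\delta$. By Fubini's theorem, there is $y$ with $|y-\psi'(u)|\le6\delta$ such that
$$\Big|\delta^{j-n}\int\theta\big(P(y,z)+R_\xi(y,z)+Q_\xi(y)\big)\,\zeta\Big(\frac{(y,z)-x^*}{\delta}\Big)dz\Big|\ge2^{-n}\mu^2. \tag{4.5}$$

Lift the segment from $\psi'(u)$ to $y$, parametrized by $[0,1]$, to a path $u(t)$ starting at $u$. Move only the $j$ variables of the chosen minor. By Cramer's rule,
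$$|\dot u|\lesssim\delta\,a_{j-1}/a_j\lesssim\kappa,\qquad\Big|\frac d{dt}\psi(u(t))\Big|\lesssim\delta .$$
The second bound holds because the derivatives of $\psi$ with respect to $y$ are ratios of $j\times j$ minors of $d\psi$ to the chosen minor. The first bound keeps the path inside $2I$, so the lift exists. Its endpoint $u'$ satisfies
$$\psi'(u')=y,\qquad|u'-u|\lesssim\kappa,\qquad|x^*-\psi(u')|\le A_1\delta,$$
for a constant $A_1$.

Let $U_\xi$ be the set of $u'\in[0,1]^n$ such that (4.5) holds with $y=\psi'(u')$ for some $x^*$ within $A_1\delta$ of $\psi(u')$. We have shown that every point of $I$ is within $O(\kappa)$ of $U_\xi$.

Divide $I$ into cubes of side $\sim\kappa$, each of which meets $U_\xi$. Any of them not contained in $U_\xi$ meets $\partial U_\xi$. The sets $U_\xi$ belong to a fixed definable family, so by (O3) and (O4) there are $O(\kappa^{1-n})$ such cubes. Therefore
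$$|I\setminus U_\xi|\lesssim\kappa. \tag{4.6}$$

**Step 3: few values for $Q_\xi$.** In (4.5) with $y=\psi'(u)$, substitute $z=\psi''(u)+(A_1+1)\delta\tilde z$. The term $Q_\xi(y)$ is constant on the slice. Apply Lemma 2 with $\eta\sim\mu^2$. It gives a set $\Sigma_u\subset\mathbb R$, *independent of $\xi$* and covered by $O(\kappa^{-1})$ unit intervals, such that
$$u\in U_\xi\ \Longrightarrow\ Q_\xi(\psi(u))\in\Sigma_u. \tag{4.7}$$

**Step 4: interpolation.** Let $m=\dim V_j$. By (C2), the space $\{Q\circ\psi:Q\in V_j\}$ has dimension $m$. Take an $L^2([0,1]^n)$-orthonormal basis $b_1,\dots,b_m$ of it.

The polynomial $\det(b_i(u_l))$ has $L^2([0,1]^{nm})$ norm $\sqrt{m!}$. By (P), its entries are bounded, and its modulus is $\gtrsim1$ on a set $\mathcal U\subset I^m$ of measure $\gtrsim1$. For $(u_1,\dots,u_m)\in\mathcal U$, Cramer's rule gives
$$\sup|Q\circ\psi|\lesssim\max_l|Q(\psi(u_l))|\qquad(Q\in V_j). \tag{4.8}$$

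By (4.6), for each $\xi\in X'$, at least half of $\mathcal U$ lies in $U_\xi^m$. By Fubini's theorem, some tuple in $\mathcal U$ lies in $U_\xi^m$ for a set of $\xi$ of measure at least $|X'|/2$.

By (4.7) and (4.8), the corresponding $Q_\xi$ lie in $O(\kappa^{-m})$ translates of a bounded multiple of $\mathcal K_j$. By (2.2), each translate projects to a set of measure $O(v_j/v_{j-1})$ in $V_j/V_{j-1}$. This proves (4.4). ∎

To finish, apply Fubini's theorem along the projections
$$\bar V=V/V_0\to V/V_1\to\dots\to V/V_n=0.$$
Lemma 6 bounds the measure of every fiber at every stage. By Lemma 5 and (4.1), the image of $\mathcal G$ in $\bar V$ has measure
$$\lesssim\kappa^{-C}v_n\prod_{j=1}^n\Big(\frac{a_{j-1}}{a_j}\Big)^{d_j}\lesssim\kappa^{-C}\prod_{j=1}^n\frac{a_{j-1}^{d_j}}{a_j^{d_j+c_j}}=\kappa^{-C}a_n^{-K}.$$
Since $a_n\gtrsim\kappa\mu$, summing over the classes $\mathcal G$ proves Proposition 1. ∎

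## 5. A transversal estimate at an even exponent

Let $p_0$ be the largest even integer not exceeding $K+n$. Since $K\ge n+2$, we can fix integers $s_0,\dots,s_n\ge1$ with $\sum2s_i=p_0$.

Fix affinely independent points $z_0,\dots,z_n\in\frac12\mathbb B$. Choose $0<c_*<\frac14$ so that every hyperplane is at distance at least $2c_*$ from some $z_i$. Put
$$\phi_i(x)=(c_*^2-|x-z_i|^2)_+^{r+1}.$$

**Proposition 7.** If $\epsilon=\epsilon(n,k)$ is small enough, then $\displaystyle\int_{\bar V}\prod_{i=0}^n|E\phi_i|^{2s_i}<\infty$.

*Proof.* **Step 1: rescaling to a broad phase.** Put $\mathcal I(P)=\max_i|E\phi_i(P)|$ and suppose $\mathcal I(P)>0$. The function $w_i(t)=\int\phi_i\,\theta(P-t)$ is continuous and compactly supported. By (O1) and (O2), it is piecewise monotone with $O(1)$ pieces.

The integral $\int e(t)w_i(t)\,dt$ is a fixed nonzero multiple of $E\phi_i(P)$. Integration by parts gives $|E\phi_i(P)|\lesssim\sup|w_i|$. So we can choose the constant term of $P$ such that
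$$\mathcal I(P)\lesssim\mathcal M:=\sup_{B,\varphi}|B|^{-\epsilon}\Big|\int\varphi\,\theta(P)\Big|<\infty.$$
The supremum is over all ellipsoids $B$ and all $\varphi\in\mathcal T_r(B)$ supported in $\mathbb B$.

Take a pair $(B,\varphi)$ within a factor $2$ of the supremum. By John's theorem and (2.3), at the cost of a constant we may replace $B$ by the smallest ellipsoid containing $B\cap\mathbb B$. This ellipsoid lies in a fixed ball.

At the cost of another constant, we may enlarge $B$ to a member of a fixed net of ellipsoids with dyadic semiaxes $\rho_1\le\dots\le\rho_n\lesssim1$. For given semiaxes, the net needs $O(\prod\rho_i^{-1})$ centers for each of $O(\prod_{i<j}\rho_j/\rho_i)$ orientations. Indeed, a rotation whose entries satisfy $|O_{ij}|\le\rho_i/\rho_j$ for $i<j$ distorts the ellipsoid only by a bounded factor. Thus the number of members with these semiaxes is
$$\lesssim\prod_{i=1}^n\rho_i^{2i-n-2}\lesssim\rho_1^{-2}b^{2-n},\qquad b=\rho_1\cdots\rho_n. \tag{5.1}$$

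We now have $B=g_B\mathbb B$ in the net, and $\varphi\in\mathcal T_r(B)$ supported in $\mathbb B$, with $|\int\varphi\theta(P)|\sim\mathcal Mb^\epsilon$. Choose a dyadic $\mu$ with
$$\mu\le b^{-1}\Big|\int\varphi\,\theta(P)\Big|<2\mu.$$
By the definition of $\mathcal M$, the polynomial $P\circ g_B$ is $\mu$-broad for a fixed $A$, with test function $\varphi\circ g_B$. Put $Y_t=\{P\in\bar V:P\circ g_B\in\Omega_t(\mu)\}$. We have shown that
$$P\in Y_{1/2},\qquad\mathcal I(P)\lesssim\mu b^{1-\epsilon}. \tag{5.2}$$

Let $T(B,\mu)$ be the integral of $\prod|E\phi_i|^{2s_i}$ over the set where (5.2) holds. It remains to sum $T(B,\mu)$ over the net and over dyadic $\mu\lesssim1$. Proposition 1 gives
$$|Y_1|\lesssim b^{-K}\mu^{-K-C\epsilon}. \tag{5.3}$$

**Step 2: a gain from transversality.** Use orthonormal affine coordinates $(\ell,x')$ centered at the center of $B$, with $\ell$ along a shortest axis. Then $|\ell|\le\rho_1$ on $B$. For some $i$, we have $|\ell|\ge c_*$ on $\operatorname{supp}\phi_i$.

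On that support, $x\mapsto(\ell^k,\ell^{k-1}x')$ is injective with Jacobian $\sim1$. For $\xi\in\mathbb R^n$ put $Q_\xi=\xi_1\ell^k+\ell^{k-1}\xi'\cdot x'$. Plancherel's theorem gives, for every $P$,
$$\int_{\mathbb R^n}|E\phi_i(P+Q_\xi)|^2\,d\xi\lesssim1.$$

We have $\sup_B|Q_\xi|<\frac12$ for all $\xi$ in a box $\Xi$ of volume $\sim\rho_1^{-\beta}$, where
$$\beta=k+(n-1)(k-1).$$
For these $\xi$, we have $Y_{1/2}-Q_\xi\subset Y_1$. Hence
$$\int_{Y_{1/2}}|E\phi_i|^2\le\frac1{|\Xi|}\int_{Y_1}\int_\Xi|E\phi_i(P+Q_\xi)|^2\,d\xi\,dP\lesssim\rho_1^\beta|Y_1|. \tag{5.4}$$

**Step 3: summation.** Put $\alpha=p_0-K\in\{n-1,n\}$. By (5.2)–(5.4),
$$T(B,\mu)\lesssim(\mu b)^{\alpha-C\epsilon}\min\{1,\rho_1^\beta(\mu b)^{-2}\}\le\rho_1^2\,(\mu b)^{\alpha-4/\beta-C\epsilon}.$$
By (5.1), the sum over all $B$ with given semiaxes is $O((\mu b)^{\lambda-C\epsilon})$, where
$$\lambda=\alpha-n+2-4/\beta.$$
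If $k=2$, then $\alpha=n$ and $\beta\ge3$. If $k\ge3$, then $\beta\ge5$. In both cases $\lambda\ge\frac15$. For small $\epsilon$, the sum over dyadic $\mu,\rho_1,\dots,\rho_n\lesssim1$ converges. ∎

We now pass to general functions. From here on, write
$$\|h\|_B=\sup\Big\{\Big|\int h\varphi\Big|:\varphi\in\mathcal T_{n+1}(B)\Big\}.$$
Let $\tau_i$ be the closed ball about $z_i$ of a sufficiently small fixed radius.

**Proposition 8.** Let $|f|\le1_F$, let $g$ be an invertible affine map, and put $b=|\det g|$. Then
$$\int_{\bar V}\prod_{i=0}^n\|fe(P)\|_{g\tau_i}^{2s_i}\,dP\lesssim b^{\,p_0-K-n-1}\prod_{i=0}^n|F\cap g\tau_i|.$$

*Proof.* We first show that, whenever $|f_i|\le1_{\tau_i}$,
$$\int_{\bar V}\prod_i|Ef_i|^{2s_i}\lesssim\prod_i\|f_i\|_1. \tag{5.5}$$

Take variables $x_{i,l}\in\mathbb R^n$ for $1\le l\le2s_i$, and put $Z=\sum_{i,l}(-1)^l\Phi(x_{i,l})$. For $\mathbf x=(x_{0,1},\dots,x_{n,1})$ and $\lambda>0$, define
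$$H_\lambda(\mathbf x)=\int\lambda^Ne^{-\pi\lambda^2|Z|^2}\prod_i\prod_{l\ge2}1_{\tau_i}(x_{i,l})\,dx_{i,l}.$$
Define $H_\lambda^+$ in the same way, with $\phi_i$ in place of $1_{\tau_i}$.

Insert the factor $e^{-\pi|P|^2/\lambda^2}$ into the left side of (5.5), where $|P|$ is the norm of the coefficient vector. Expanding the powers and integrating in $P$ bounds the result by
$$\sup_{\mathbf x\in\prod\tau_i}H_\lambda(\mathbf x)\,\prod_i\|f_i\|_1.$$

For $\mathbf x,\mathbf x'\in\prod\tau_i$, there is a unique affine map taking $\mathbf x$ to $\mathbf x'$. It is close to the identity, so it maps each $\tau_i$ into a region where $\phi_i\gtrsim1$. Because the signs in $Z$ sum to zero, applying it to all variables transforms $Z$ by a linear map, of norm at most $2$. Hence
$$H_\lambda(\mathbf x)\lesssim H^+_{\lambda/2}(\mathbf x').$$
Averaging in $\mathbf x'$ and using Proposition 7, we get
$$H_\lambda(\mathbf x)\lesssim\int H^+_{\lambda/2}(\mathbf x')\prod_i\phi_i(x'_{i,1})\,d\mathbf x'\le\int_{\bar V}\prod_i|E\phi_i|^{2s_i}\lesssim1.$$
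Letting $\lambda\to\infty$ proves (5.5).

Expanding test functions in Fourier series gives
$$\|fe(P)\|_{\tau_i}\lesssim\sum_{\xi\in\mathbb Z^n}(1+|\xi|)^{-n-1}\big|E\big(f1_{\tau_i}e(\xi\cdot x)\big)(P)\big|.$$
Jensen's inequality and (5.5) now prove the proposition when $g$ is the identity. The general case follows from (2.1) and the identity $\|fe(P)\|_{g\tau_i}=b\,\|(f\circ g)e(P\circ g)\|_{\tau_i}$. ∎

## 6. The extension estimate

In this section $\epsilon\in(0,1)$ is a new parameter. For $b>0$, write $[b]=\max(b,1/b)$. Let $\tau_i'$ be the ball concentric with $\tau_i$ of half the radius.

**Lemma 9.** Let $h\in L^1(\mathbb R^n)$ with $|h|\le1$, and put $\sigma=|\int h|$. There is an invertible affine map $g$, with $b=|\det g|$, such that
$$\sigma^{p_0}\lesssim[b]^{\epsilon p_0}\prod_{i=0}^n\|h\|_{g\tau_i'}^{2s_i}.$$

*Proof.* Assume $\sigma>0$. Fix a large integer $m=m(n,k)$. The exponents $C$ below do not depend on $m$.

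**Step 1: a stopping time.** Let $U\ge0$ be a convex polynomial of degree at most $2m$ that tends to infinity at infinity. By John's theorem, there is an affine map $g_U$ such that $W=U\circ g_U-\min U$ satisfies
$$\mathbb B\subset\{W\le1\}\subset n\mathbb B.$$
Then $W$ has bounded coefficients and, by convexity, grows at least linearly. So $e^{-W}$ lies in a bounded subset of the Schwartz space, and
$$M(U):=\int e^{-U}\sim e^{-\min U}|\det g_U|.$$
For a unit affine function $\ell$, put $U_\ell=U+(\ell\circ g_U^{-1})^{2m}$. Then $M(U_\ell)\le(1-c)M(U)$ for a fixed $c>0$.

Start with $U=t|x|^2$, where $t$ is so small that $|\int he^{-U}|\ge\sigma/2$. Replace $U$ by $U_\ell$ whenever some $\ell$ satisfies
$$\Big|\int h\,(e^{-U}-e^{-U_\ell})\Big|\le c'\sigma\,[M(U)]^{-\epsilon}.$$
The numbers $M(U)$ decrease geometrically. So, for small $c'=c'(\epsilon)$, these errors sum to at most $\sigma/4$. Thus $M(U)\ge|\int he^{-U}|\ge\sigma/4$ throughout, and the process stops.

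For the final $U$, put $b_U=|\det g_U|$, $\tilde h=b_U\,h\circ g_U$ and $\tilde\sigma=\sigma[b_U]^{-\epsilon}$. Every unit affine function $\ell$ satisfies
$$\Big|\int\tilde h\,e^{-W}(1-e^{-\ell^{2m}})\Big|\gtrsim e^{\min U}\sigma\,[M(U)]^{-\epsilon}\gtrsim\tilde\sigma. \tag{6.1}$$

**Step 2: a heavy point off every hyperplane.** We claim that, for every unit affine $\ell$, there are $L\ge1$ and $x\in\mathbb R^n$ such that
$$|x|\le L,\qquad|\ell(x)|\ge1/L,\qquad\|\tilde h\|_{B(x,\rho)}\gtrsim\tilde\sigma L^m\rho^C\quad(0<\rho\le1/L). \tag{6.2}$$

Take a Whitney partition of unity on $\{\ell\ne0\}$, subordinate to boundedly overlapping balls $B(y,t)$. Choose each radius $t$ comparable to, and at most, $\frac14\min(1,|\ell(y)|)$. Attach to each ball the number $L=(2+|y|)/t$.

The corresponding piece of $e^{-W}(1-e^{-\ell^{2m}})$ lies in $O(L^{-2m})\mathcal T_{n+1}(B(y,t))$. Also $\sum L^{-m}\lesssim1$ when $m>n$. So by (6.1), some ball satisfies
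$$\|\tilde h\|_{B(y,t)}\gtrsim\tilde\sigma L^m.$$

By a partition of unity, there is $y'\in B(y,t)$ with $\|\tilde h\|_{B(y',t/2)}\ge c(n)\|\tilde h\|_{B(y,t)}$. Iterate this step. The centers converge to a point $x$ with $|x-y|\le2t$, and the $l$-th ball lies in $B(x,3\cdot2^{-l}t)$. Together with (2.3), this proves (6.2).

**Step 3: a simplex.** Apply (6.2) $n+1$ times, each time to a hyperplane containing the points already chosen. This gives points $x_0,\dots,x_n$ and numbers $L_0,\dots,L_n$. Put $L=\max L_i$.

Let $g'$ be the affine map with $g'z_i=x_i$. Its linear part has norm $O(L)$, and $|\det g'|\gtrsim L^{-n}$. Hence $g'\tau_i'$ contains a ball $B(x_i,\rho)$ with $L^{-C}\lesssim\rho\le1/L$. By (2.3) and (6.2),
$$\|\tilde h\|_{g'\tau_i'}\gtrsim\tilde\sigma L_i^mL^{-C}.$$
Put $g=g_Ug'$. Since $[b_U]\lesssim L^n[b]$, we obtain
$$\prod_i\|h\|_{g\tau_i'}^{2s_i}\gtrsim\sigma^{p_0}[b]^{-\epsilon p_0}L^{2m-C}.$$
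Taking $2m\ge C$ completes the proof. ∎

### Proof of the upper bounds in Theorems A and B

Let $K+n<p<\infty$ and $|f|\le1_F$, with $0<|F|<\infty$. We prove
$$\|Ef\|_p\lesssim|F|^{1-K/p}. \tag{6.3}$$
By (2.1), this inequality is invariant under dilations, so assume $|F|=1$.

Apply Lemma 9 to $h=fe(P)$, so that $\sigma=|Ef(P)|\le1$. Since $\|h\|_{g\tau_i'}\lesssim b$, the lemma also gives $\sigma\lesssim[b]^\epsilon\min(1,b)$. Therefore
$$|Ef(P)|^p\lesssim[b]^{\epsilon p}\min(1,b)^{p-p_0}\prod_i\|fe(P)\|_{g\tau_i'}^{2s_i}.$$

For all $g_1$ in a fixed small neighborhood of the identity, (2.3) gives $\|h\|_{g\tau_i'}\lesssim\|h\|_{gg_1\tau_i}$. Let $dg$ be left Haar measure on the affine group, and continue to write $b=|\det g|$. Then
$$|Ef(P)|^p\lesssim\int[b]^{\epsilon p}\min(1,b)^{p-p_0}\prod_i\|fe(P)\|_{g\tau_i}^{2s_i}\,dg.$$
Integrating in $P$ and applying Proposition 8, we get
$$\|Ef\|_p^p\lesssim\int\omega(b)\prod_i|F\cap g\tau_i|\,dg,\qquad\omega(b)=[b]^{\epsilon p}\min(1,b)^{p-p_0}\,b^{\,p_0-K-n-1}.$$
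Since $p_0\le K+n<p$, for small $\epsilon$ we have $\omega(b)\le1+b^{-\gamma}$ with some $0<\gamma<1$.

For affinely independent $y=(y_0,\dots,y_n)$, let $g_y$ be the affine map with $g_yz_i=y_i$. The set $\{g:y_i\in g\tau_i\text{ for all }i\}$ is the left translate by $g_y$ of a fixed compact set. By Fubini's theorem and (2.4),
$$\|Ef\|_p^p\lesssim\int_{F^{n+1}}\big(1+|\det g_y|^{-\gamma}\big)\,dy\lesssim1.$$

This proves (6.3) for every $p\in(K+n,\infty)$. The corresponding exponent $q=p/(p-K)$ is less than $p$. So the Marcinkiewicz interpolation theorem gives the strong estimate in Theorem B. The case $p=\infty$ is trivial. Hölder's inequality gives the stated range on the unit cube, and $f=1_{[0,1]^n}$ gives the convergence in Theorem A. ∎

## 7. Necessity

The condition $K/p+1/q\le1$ follows from (2.1) by testing on $1_{[0,\delta]^n}$. It remains to show that $E1_{[0,1]^n}\notin L^p$ for $p\le K+n$. We use thin slabs in varying directions, as in [3, 4], and include the argument to cover the endpoint.

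Write $x=(x_1,x')$. Let $a$ be an affine function mapping $[0,1]^{n-1}$ into $[\frac14,\frac34]$, and put $g(x)=(a(x')+\delta x_1,x')$. With $Q=P\circ g$,
$$E1_{[0,1]^n}(P)=\delta\int_{g^{-1}[0,1]^n}e(Q(x))\,dx.$$
Suppose $Q$ lies in a small neighborhood $\mathcal N\subset\bar V$ of $x_1^k$. By the first derivative test, the region $|x_1|>T$ contributes $O(T^{1-k})$ to the integral when $T$ is large. Also $\int_{\mathbb R}e(t^k)\,dt\ne0$.

Choose $T$ large, then $\mathcal N$ small, and let $\delta<1/(4T)$. We obtain $|E1_{[0,1]^n}|\gtrsim\delta$ on the set
$$\mathcal N_{\delta,a}=\{P:P\circ g\in\mathcal N\},$$
which has measure $\sim\delta^{-K}$.

For $P\in\mathcal N_{\delta,a}$, the coefficient of $x_1^k$ is $\sim\delta^{-k}$. The coefficient of $x_1^{k-1}$, divided by that of $x_1^k$, is $-ka(x')+O(\delta)$. So these sets have bounded overlap when $\delta$ is dyadic and $a$ runs over a $\delta$-separated family of $\sim\delta^{-n}$ affine functions. Hence
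$$\|E1_{[0,1]^n}\|_p^p\gtrsim\sum_{\delta}\delta^{\,p-K-n},$$
which diverges for $p\le K+n$. This completes the proofs of Theorems A and B. ∎
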